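\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\Imag}{Im}

\title[Singular Values in Large Spaces of Matrices]{Singular Values in Large Spaces of Matrices: The Rank Limit of Nuclear Norm Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how large the rank of a matrix may be if nuclear norm minimization is to recover it from freely designed linear measurements. For $n\times n$ matrices the critical relative rank is $0.2763\ldots$. Below it, a fixed fraction of the $n^2$ measurements can be saved. Above it, every design that recovers all matrices of rank $r$ needs $n^2-O(n)$ measurements, although $4r(n-r)$ measurements determine these matrices. This follows from a general theorem: every space of matrices of dimension much larger than $n$ contains a matrix whose singular values decay at least as fast as those of the Marchenko--Pastur law. The same theorem gives the optimal radii of large Euclidean sections of the Schatten classes.
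\end{abstract}

\maketitle

{\bf AMS (MOS) Subject Classification Numbers}: 15A18, 46B07, 46L54, 60B20, 90C25

\medskip

{\bf Key words:} Low-rank recovery, null space property, Schatten class, Euclidean section, matrix Dyson equation

\section{Introduction}

The subject of this paper is the recovery of low-rank matrices by nuclear norm minimization when the linear measurements are chosen in the best possible way.

More precisely, we look for the smallest $m$ that admits a linear map $\Ac:\R^{n\times n}\to\R^m$ with the following property: every matrix $X$ of rank at most $r$ is the unique matrix of least nuclear norm with data $\Ac(X)$. We are interested in ranks proportional to $n$.

Recovery guarantees for this method go back to \cite{RFP10}, and $O(rn)$ Gaussian measurements suffice \cite{CP11}. Explicit thresholds for Gaussian measurements were derived in \cite{RXH11} and improved in \cite{OH10}. The authors of \cite{ENP12} showed that $4r(n-r)$ generic measurements determine all matrices of rank at most $r\le n/2$, and they proposed this number as the benchmark for nuclear norm minimization; see also \cite{Xu18}. The Gaussian thresholds fall well short of the benchmark. To our knowledge it has remained open whether a better design can close the gap.

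We show that it cannot. Put
\begin{equation}\label{eq:beta}
\beta_*=\frac{2\vartheta-\sin 2\vartheta}{\pi}=0.2763\ldots~,\qquad \vartheta=\arcsin 2^{-1/3},
\end{equation}
and let $r/n\to\beta$. The best design saves $\Theta(n^2)$ of the $n^2$ measurements when $\beta<\beta_*$, but only $\Theta(n)$ when $\beta_*<\beta<1/2$. The benchmark saves $(n-2r)^2$ in both ranges. We obtain the critical rank for every aspect ratio, and for every Schatten quasi-norm in place of the nuclear norm. For $\ell_1$ minimization the analogous constant is $0.239\ldots$, which appears in \cite{Sch75} and \cite{DMT07}.

Behind this result is a geometric question: how close to equal can the singular values of {\em all} the matrices in a large subspace be? For vectors, the authors of \cite{SW24} proved that no subspace of $\R^n$ of large dimension has a better ratio of $\ell_p$ norm to $\ell_2$ norm than a Gaussian vector, for $1\le p<2$. They point to the corresponding scaling constants of the Schatten classes, which matter in quantum information theory \cite{ASW10,AS17}, but do not determine them. Their proof uses the fact that every Gaussian vector has Gaussian coordinates. This has no direct matrix analogue, since a Gaussian matrix can be a multiple of an orthogonal matrix with probability one. We prove that the Marchenko--Pastur law is nevertheless extremal as soon as the dimension of the subspace is much larger than $n$.

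Our proof relies on the comparison of Gaussian matrices with their free models in \cite{BBvH23} and on the noncommutative Khintchine inequality of \cite{LP91,PR17}. The main new ingredient is a sharp inequality for the matrix Dyson equation, valid for an arbitrary covariance.

Section \ref{sec2} fixes the notation and quotes the results we need. Section \ref{sec3} contains the theorem on subspaces, its proof, and the optimal scaling constants. In section \ref{sec4} we apply it to low-rank recovery and to entangled subspaces. Section \ref{sec5} summarizes the results and lists what remains open.

\section{Background\label{sec2}}

Let $M_{n,N}$ be the space of complex $n\times N$ matrices, with $n\le N$. Subspaces and dimensions are always taken over $\R$, so spaces of real or of Hermitian matrices are included. In asymptotic statements $n$ tends to infinity through some infinite set of integers, $N$ depends on $n$, and $n/N\to\gamma\in(0,1]$.

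\subsection{Problem Definition and Notations}

The {\em profile} of a probability measure $\nu$ on $[0,\infty)$ is the nonincreasing function
\[ \alpha\mapsto\inf\{t>0~:~\nu((t,\infty))\le\alpha\}~,\qquad 0<\alpha<1 . \]
Measures converge weakly exactly when their profiles converge at the continuity points of the limit profile.

A matrix $X\in M_{n,N}$ has singular values $\sigma_1\ge\cdots\ge\sigma_n$. We write $\nu_X=\frac1n\sum_i\delta_{\sigma_i}$, and $f_X(\alpha)=\sigma_{\lfloor\alpha n\rfloor+1}$ for the profile of $\nu_X$. Schatten norms are normalized:
\[ \norm{X}_p=\norm{f_X}_{L^p(0,1)}=\Big(\frac1n\sum_{i=1}^n\sigma_i^p\Big)^{1/p},\qquad 0<p<\infty . \]
The operator norm is $\norm{X}$, and $\norm{X}_{HS}^2=\Tr XX^*$. Recall that $\norm{\cdot}_p^p$ is subadditive for $p\le1$, and that Mirsky's inequality gives
\begin{equation}\label{eq:mirsky}
\norm{f_X-f_Y}_p\le\norm{X-Y}_p~,\qquad p\ge1 .
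\end{equation}

The singular values of a matrix with independent $\mathcal{N}(0,1/N)$ entries follow the Marchenko--Pastur law $\nu_\gamma$ in the limit \cite{MP67}. It has density
\begin{equation}\label{eq:MP}
\frac{\sqrt{(t_+^2-t^2)(t^2-t_-^2)}}{\pi\gamma t}~,\qquad t_-<t<t_+~,\qquad t_\pm=1\pm\sqrt\gamma .
\end{equation}
Its profile $q_\gamma$ is positive, strictly decreasing and smooth on $(0,1)$. It depends continuously on $\gamma$, and $\norm{q_\gamma}_2=1$.

\medskip

{\bf Definition.} A profile $f$ is {\em $\gamma$-steep} if $f/q_\gamma$ is nonincreasing on $(0,1)$.

\medskip

Thus between any two points a steep profile drops by at least the same factor as $q_\gamma$. In statistics this comparison is called the star-shaped order.

Let $\F=\R$ or $\C$, and let $0<p\le1$. An $\R$-linear map $\Ac:\F^{n\times N}\to\R^m$ is {\em $(p,r)$-exact} if every $X$ of rank at most $r$ is the unique solution of
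\[ \min\norm{Y}_p\quad\mbox{subject to}\quad\Ac(Y)=\Ac(X) . \]
The case $p=1$ is nuclear norm minimization. Our problem is to find
\[ D_p(n,N,r)=\max\{\dim\ker\Ac~:~\Ac\mbox{ is $(p,r)$-exact}\}, \]
which is the number of measurements saved by the best design.

Next we describe Gaussian matrices and their free models. A {\em Gaussian matrix} is a sum $Y=\sum_{i=1}^kg_iA_i$, with $A_i\in M_{n,N}$ and $g=(g_i)$ a standard real Gaussian vector. We use the two parameters
\[ V(Y)=\max\Big\{\Big\|\sum_iA_iA_i^*\Big\|,\Big\|\sum_iA_i^*A_i\Big\|\Big\}^{1/2},\qquad
v(Y)=\max_{x\in\R^k,\,|x|=1}\Big\|\sum_ix_iA_i\Big\|_{HS}. \]
Put $d=n+N$, let $\xi_1,\ldots,\xi_k$ be a free semicircular family with trace $\tau$, and set
\[ \hat A_i=\begin{bmatrix}0&A_i\\A_i^*&0\end{bmatrix},\qquad S=\sum_i\hat A_i\otimes\xi_i~,\qquad \eta(W)=\sum_i\hat A_iW\hat A_i . \]
Let $\mu$ be the spectral measure of $S$ with respect to $\Tr\otimes\tau$. It has mass $d$, and it is the sum of $n\nu^{free}_Y$, the reflection of $n\nu^{free}_Y$, and $(N-n)\delta_0$, where $\nu^{free}_Y$ is a probability measure on $[0,\infty)$. We call $\nu^{free}_Y$ the {\em free law} of $Y$. Finally, for $\Imag z>0$ let
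\[ G(z)=(\mathrm{id}\otimes\tau)\big((z-S)^{-1}\big),\qquad\mbox{so that}\qquad\Tr G(z)=\int\frac{d\mu(x)}{z-x} . \]
The matrix $G(z)$ has negative definite imaginary part. It is block diagonal, because conjugation by $\mathrm{diag}(I_n,-I_N)$ has the same effect on $S$ as the symmetry $\xi_i\mapsto-\xi_i$.

\subsection{Existing Results}

Exactness depends only on the kernel of the measurement map.

\begin{thm}\label{t:nsp}
(\cite{OH10}, Lemma 6, for $p=1$; \cite{YS16,Fou18} in general.) For $0<p\le1$, the map $\Ac$ is $(p,r)$-exact if and only if every nonzero $X\in\ker\Ac$ satisfies
\begin{equation}\label{eq:nsp}
\sum_{i\le r}\sigma_i(X)^p<\sum_{i>r}\sigma_i(X)^p .
\end{equation}
\end{thm}

We need three facts about Gaussian matrices.

\begin{thm}\label{t:known}
Let $Y=\sum_ig_iA_i$ be a Gaussian matrix, and let $\hat Y=\sum_ig_i\hat A_i$.
\begin{enumerate}
\item (Dyson equation; see \cite{HRS07} or \cite{MS17}, Chapter 9.) For $\Imag z>0$,
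\begin{equation}\label{eq:dyson}
G(z)^{-1}=z-\eta(G(z)) .
\end{equation}
\item (\cite{BBvH23}, Lemma 2.5 and Theorem 2.7.) We have $\norm{S}\le2V(Y)$. There is an absolute constant $C$ such that for every integer $j\ge1$,
\[ \Big|\Big(\frac1d\,\E\Tr\hat Y^{2j}\Big)^{\frac1{2j}}-\Big(\frac1d\int x^{2j}d\mu\Big)^{\frac1{2j}}\Big|\le Cj^{3/4}\sqrt{v(Y)V(Y)} . \]
\item (\cite{LP91} for $p=1$, \cite{PR17} for $p<1$.) For $0<p\le1$ there is a decomposition $A_i=A_i'+A_i''$ such that
\[ \Tr\Big(\sum_iA_i'A_i'^*\Big)^{p/2}+\Tr\Big(\sum_iA_i''^*A_i''\Big)^{p/2}\le C_p\,n\,\E\norm{Y}_p^p , \]
where $C_p$ depends only on $p$.
\end{enumerate}
\end{thm}

\section{New Results on Spaces of Matrices\label{sec3}}

Our main theorem assumes nothing about the subspaces except their dimension.

\begin{thm}\label{t:main}
Let $0<p\le1$, and let $K_n\subset M_{n,N}$ be subspaces with $\dim K_n/n\to\infty$. Along a subsequence there are matrices $X_n\in K_n$ with $\norm{X_n}_p=1$ whose profiles converge almost everywhere to a $\gamma$-steep profile $f$.
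\end{thm}

\begin{remark}
The limit may have $\norm{f}_p<1$. In that case the missing mass is carried by the $o(n)$ largest singular values of $X_n$, so these matrices are even further from having equal singular values.
\end{remark}

The next result shows that $q_\gamma$ cannot be replaced by a steeper profile, and that Theorem \ref{t:main} fails when the dimension is a small multiple of $n$. Its first part is a standard form of Dvoretzky's theorem \cite{FLM77,AS17}.

\begin{thm}\label{t:sharp}
Let $0<\eps<1$ and $2\le s<\infty$. There is $c>0$ such that the following exist for all large $n$.
\begin{enumerate}
\item A subspace of $\R^{n\times N}$ of dimension at least $cn^{1+2/s}$, in which every nonzero matrix has a multiple $X$ with $\norm{f_X-q_\gamma}_s\le\eps$.
\item A subspace of $\R^{n\times N}$ of dimension at least $cn$, in which every nonzero matrix has a multiple $X$ with $\norm{f_X-1}_2\le\eps$.
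\end{enumerate}
\end{thm}

Together the two theorems determine the scaling constants of the Schatten classes.

\begin{corollary}\label{c:radii}
\mbox{}
\begin{enumerate}
\item If $0<p<s<\infty$ and $\dim K_n/n\to\infty$, then
\[ \liminf_{n\to\infty}\ \max_{0\ne X\in K_n}\frac{\norm{X}_s}{\norm{X}_p}\ \ge\ \frac{\norm{q_\gamma}_s}{\norm{q_\gamma}_p} . \]
\item If $0<p<\infty$ and $k_n=o(n^{1+2/\max(p,2)})$, there are subspaces of dimension $k_n$ on which $\norm{X}_p/\norm{X}_2$ tends uniformly to $\norm{q_\gamma}_p$.
\end{enumerate}
\end{corollary}

For example, let $N=n$ and $n\ll k\ll n^2$. The largest $\lambda$ such that $\norm{X}_1\ge\lambda\norm{X}_2$ holds on some $k$-dimensional subspace is $\frac{8}{3\pi}+o(1)$. For $k=o(n)$ it is $1-o(1)$.

These statements are proved in subsection \ref{sub3.3}, after two subsections of preparation.

\subsection{Analysis of the Dyson equation}

The goal here is Lemma \ref{l:free}. Its proof uses the following pair of functions. Throughout, $\arccot$ takes values in $(0,\pi)$, and
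\[ \chi(\theta)=\theta-\sin\theta\cos\theta , \]
which is increasing. For $i\in\{1,2\}$ we write $i'=3-i$.

\begin{lemma}\label{l:scalar}
Let $a_1,a_2$ be real numbers with $a_1+a_2>0$. Put $\varphi_i=\arccot a_i$, $\kappa=a_1a_2-1$, and
\[ F_i(u)=(1+u^2)\big(a_{i'}+\kappa(\arccot u-\varphi_i)\big)-(\kappa+2)u+a_i-a_{i'} . \]
Let $H_i=F_i$ on $[a_i,\infty)$ and $H_i=0$ elsewhere. Then $F_i(a_i)=0$, the function $H_i$ is nonnegative, nondecreasing and convex, and
\begin{equation}\label{eq:FH}
F_i(u)\ge H_i(u)-H_{i'}(-u)\qquad\mbox{for all }u\in\R .
\end{equation}
\end{lemma}

\begin{lemma}\label{l:free}
For every Gaussian matrix $Y$ in $M_{n,N}$, the profile of $\nu^{free}_Y$ is $(n/N)$-steep.
\end{lemma}

\begin{remark}
It was shown in \cite{AEK20} that $\mu$ is absolutely continuous away from zero. Lemma \ref{l:free} amounts to the sharp bound for its density in terms of its tail. The factorization in Step 1 below is a variant of the balanced polar decomposition of \cite{AEK19}. The identity (\ref{eq:logdet}) is of a known type, see \cite{HLN07}; we include its proof.
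\end{remark}

{\bf Proof of Lemma \ref{l:scalar}}

Write $\theta=\arccot u$. Differentiation gives $F_i(a_i)=F_i'(a_i)=0$ and
\[ F_i''(u)=2\big(a_{i'}-\kappa\varphi_i+\kappa\chi(\theta)\big),\qquad F_i''(a_i)=\frac{2(a_1+a_2)}{1+a_i^2}>0 . \]
In particular $F_i''$ is monotone. If $\kappa\le0$, it is nondecreasing in $u$. If $\kappa>0$, then $a_1,a_2>0$, and the limit of $F_i''$ at $+\infty$ is
\[ 2(a_{i'}-\kappa\varphi_i)=2\big(\varphi_i+a_{i'}(1-\varphi_i\cot\varphi_i)\big)>0 , \]
because $\varphi\cot\varphi<1$ on $(0,\pi)$. In both cases $F_i''>0$ on $[a_i,\infty)$. This proves the assertions about $H_i$.

The angle $\omega=\pi-\varphi_1-\varphi_2$ lies in $(0,\pi)$ and satisfies $\cot\omega=-\kappa/(a_1+a_2)$. Since $\arccot u+\arccot(-u)=\pi$, we get
\begin{equation}\label{eq:reflect}
F_i(u)+F_{i'}(-u)=(1+u^2)(a_1+a_2)(1-\omega\cot\omega)\ge0 .
\end{equation}
For $u\le-a_{i'}$ this is (\ref{eq:FH}). For $u\ge a_i$ both sides of (\ref{eq:FH}) are equal.

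It remains to show that $F_i\ge0$ on $[-a_{i'},a_i]$. As $F_i''$ is monotone and positive at $a_i$, there is a point $u_0$ of this interval such that $F_i$ is concave on $[-a_{i'},u_0]$ and convex on $[u_0,a_i]$. On the second piece $F_i\ge0$, because of the double zero at $a_i$. By (\ref{eq:reflect}) we also have $F_i(-a_{i'})\ge0$. Concavity then gives $F_i\ge0$ on the first piece. \hfill$\Box$

\medskip

{\bf Proof of Lemma \ref{l:free}}

In this proof $\gamma=n/N$. For $z=t+\ii y$ with $y>0$, put
\[ \rho_y(t)=-\frac1\pi\Imag\Tr G(z),\qquad\Psi_y(t)=\int_t^\infty\rho_y(x)\,dx,\qquad e(z)=y\,|\Tr G(z)| . \]
As $y\downarrow0$, the measures $\rho_y(t)dt$ converge weakly to $\mu$. The functions $\Psi_y$ and $e$ are bounded by $d$. If $t$ is not an atom of $\mu$, then $\Psi_y(t)\to\Psi(t):=\mu((t,\infty))$ and $e(t+\ii y)\to0$.

\smallskip

{\em Step 1: reduction to scalar equations.} Write $G(z)=R-\ii B$ with $R,B$ Hermitian and $B>0$. The matrix $B^{-1/2}RB^{-1/2}$ is Hermitian and block diagonal. Choose an orthonormal eigenbasis $(e_j)_{j\in I_1\cup I_2}$ adapted to the two blocks, with $|I_1|=n$ and $|I_2|=N$. Let $u_j$ be the eigenvalues, and put
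\[ \theta_j=\arccot u_j~,\qquad w_j=\sin^2\theta_j=\frac1{1+u_j^2}~,\qquad x_j=B^{1/2}e_j~, \]
\[ b_j=|x_j|^2>0~,\qquad c_{jl}=\sum_i|\ip{\hat A_ix_j}{x_l}|^2 . \]
The numbers $c_{jl}$ are nonnegative and symmetric. They vanish when $j$ and $l$ belong to the same block. We have
\[ G=\sum_l(u_l-\ii)\,x_lx_l^*~,\qquad\ip{G^{-1}x_j}{x_j}=\frac1{u_j-\ii}=w_j(u_j+\ii) . \]
Evaluate both sides of (\ref{eq:dyson}) as quadratic forms at $x_j$. The imaginary and real parts are
\begin{align}
w_j&=yb_j+\sum_lc_{jl}~,\label{eq:im}\\
tb_j&=w_ju_j+\sum_lc_{jl}u_l .\label{eq:re}
\end{align}

\smallskip

{\em Step 2: the density and the tail in terms of the angles.} Note that $\sum_jb_j=\Tr B=\pi\rho_y(t)$ and $\sum_jb_ju_j=\Tr R$. Both $y\Tr B$ and $y|\Tr R|$ are at most $e(z)$. Summing (\ref{eq:im}) over each block gives
\begin{equation}\label{eq:balance}
\Big|\sum_{j\in I_1}w_j-\sum_{j\in I_2}w_j\Big|\le e(z) .
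\end{equation}
Now sum (\ref{eq:re}) over all $j$, and use (\ref{eq:im}) and $2w_ju_j=\sin2\theta_j$. This gives
\begin{equation}\label{eq:density}
\sum_j\sin2\theta_j=\pi t\rho_y(t)+y\Tr R .
\end{equation}

Let $\ell(z)=\log\det B+\sum_j\log(u_j-\ii)$, with principal logarithms. It is a continuous logarithm of $\det G(z)$, hence holomorphic, and $\Imag\ell=-\sum_j\theta_j$. Let
\[ h(z)=\Tr\big(G\,\eta(G)\big)=z\Tr G-d . \]
We claim that
\begin{equation}\label{eq:logdet}
\int\log(z-x)\,d\mu(x)=-\ell(z)+\frac12h(z) .
\end{equation}
The two expressions for $h$ give $h'=2\Tr(\eta(G)G')$ and $h'=z\Tr G'+\Tr G$. By (\ref{eq:dyson}), $\ell'=\Tr(G^{-1}G')=z\Tr G'-h'/2$. So both sides of (\ref{eq:logdet}) have derivative $\Tr G$. For $z=\ii y$ with $y\to\infty$ we have $zG\to I$, hence $u_j\to0$ and $h\to0$. Both sides are then $d\log z+o(1)$, which proves the claim.

The imaginary part of (\ref{eq:logdet}) reads
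\[ \pi\Psi_y(t)=\sum_j\theta_j+\frac12\big(y\Tr R-\pi t\rho_y(t)\big). \]
With (\ref{eq:density}) this becomes
\begin{equation}\label{eq:tail}
\sum_j\chi(\theta_j)=\pi\Psi_y(t)-y\Tr R .
\end{equation}

\smallskip

{\em Step 3: a family of linear inequalities.} From now on $t>0$. Fix $a_1,a_2$ as in Lemma \ref{l:scalar}. The constants in the $O(\cdot)$ terms depend only on them. Consider
\[ \Sigma(z)=\sum_{j\in I_1}w_jF_1(u_j)+\sum_{j\in I_2}w_jF_2(u_j) . \]
For $j\in I_i$ we have
\[ w_jF_i(u_j)=a_{i'}-\kappa\varphi_i+\kappa\chi(\theta_j)-\sin2\theta_j+(a_i-a_{i'})w_j . \]
Put $\Gamma=n(a_2-\kappa\varphi_1)+N(a_1-\kappa\varphi_2)$. Then (\ref{eq:balance}), (\ref{eq:density}) and (\ref{eq:tail}) yield
\begin{equation}\label{eq:Sigma}
\Sigma(z)=\Gamma+\kappa\pi\Psi_y(t)-\pi t\rho_y(t)+O(e(z)) .
\end{equation}

Next we bound $\Sigma(z)$ from below. Since $tb_j>0$, equation (\ref{eq:re}) shows that for $j\in I_i$,
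\[ -u_j\le\sum_{l\in I_{i'}}\frac{c_{jl}}{w_j}\,u_l+\frac{yb_j}{w_j}\cdot0 . \]
By (\ref{eq:im}) the right-hand side is a convex combination. The function $H_{i'}$ is nondecreasing and convex, so
\[ w_jH_{i'}(-u_j)\le\sum_{l\in I_{i'}}c_{jl}H_{i'}(u_l)+yb_jH_{i'}(0) . \]
Sum over $j\in I_i$, and use $\sum_jc_{jl}\le w_l$ and $H_{i'}\ge0$. We get
\[ \sum_{j\in I_i}w_jH_{i'}(-u_j)\le\sum_{l\in I_{i'}}w_lH_{i'}(u_l)+H_{i'}(0)\,e(z) . \]
Adding these inequalities for $i=1,2$ and applying (\ref{eq:FH}), we obtain
\[ \Sigma(z)\ge-\big(H_1(0)+H_2(0)\big)e(z). \]

Insert this in (\ref{eq:Sigma}), integrate against a nonnegative continuous function with compact support in $(0,\infty)$, and let $y\downarrow0$. The result is the inequality of measures
\[ \pi t\,d\mu(t)\le\big(\Gamma+\kappa\pi\Psi(t)\big)\,dt\qquad\mbox{on }(0,\infty) . \]
Hence $\Psi$ is locally Lipschitz on $(0,\infty)$. At every $t>0$ where $\rho(t)=-\Psi'(t)$ exists,
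\begin{equation}\label{eq:linear}
\pi t\rho(t)\le\Gamma+\kappa\pi\Psi(t)\qquad\mbox{whenever }a_1+a_2>0 .
\end{equation}

\smallskip

{\em Step 4: the case of equality.} Let $\rho^0$ and $\Psi^0$ be the density and the tail of $n\nu_\gamma$. We claim that for every $t_0\in(t_-,t_+)$ there are $a_1,a_2$ with $a_1+a_2>0$ and
\begin{equation}\label{eq:equal}
\pi t_0\rho^0(t_0)=\Gamma+\kappa\pi\Psi^0(t_0) .
\end{equation}
To see this, apply the previous steps to the Gaussian matrix with independent $\mathcal N(0,1/N)$ entries. By symmetry $G=\mathrm{diag}(G_1I_n,G_2I_N)$ with scalars $G_1,G_2$. Equation (\ref{eq:dyson}) reads $1/G_1=z-G_2$ and $1/G_2=z-\gamma G_1$. Therefore
\[ \gamma zG_1^2-(z^2+\gamma-1)G_1+z=0~,\qquad G_2=\gamma G_1+\frac{1-\gamma}{z} . \]
The discriminant of the quadratic equation is $(z^2-t_-^2)(z^2-t_+^2)$. It follows that $G_1(t_0+\ii y)$ and $G_2(t_0+\ii y)$ have nonreal limits as $y\downarrow0$, that $\rho_y(t_0)\to\rho^0(t_0)$, and that the free law is $\nu_\gamma$.

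In this model $u_j$ takes a single value on each block $I_i$. Let $a_i$ be its limit. For $j\in I_1$, equations (\ref{eq:im}) and (\ref{eq:re}) give $w_j(a_1+a_2)=t_0b_j>0$ in the limit, so $a_1+a_2>0$. Since $F_i(a_i)=0$, we have $\Sigma(t_0+\ii y)\to0$. Now (\ref{eq:Sigma}) gives (\ref{eq:equal}).

\smallskip

{\em Step 5: integration.} We return to an arbitrary $Y$. On the interval
\[ J=\{t>0~:~0<\Psi(t)<n\} \]
define $t_0(t)=q_\gamma(\Psi(t)/n)$. This function is locally Lipschitz, and $\Psi^0(t_0(t))=\Psi(t)$. Apply (\ref{eq:linear}) with the pair $a_1,a_2$ that Step 4 attaches to $t_0(t)$. We find $t\rho(t)\le t_0\rho^0(t_0)$ for almost every $t\in J$. Hence
\[ t_0'(t)=\frac{\rho(t)}{\rho^0(t_0(t))}\le\frac{t_0(t)}t , \]
and $t/t_0(t)$ is nondecreasing on $J$.

Let $f$ be the profile of $\nu_Y^{free}$. If $f(\alpha)>0$, the continuity of $\Psi$ gives $\Psi(f(\alpha))=\alpha n$. Then $f(\alpha)\in J$ and $t_0(f(\alpha))=q_\gamma(\alpha)$. Since $f$ is nonincreasing, $f/q_\gamma$ is nonincreasing on the set where $f>0$, and hence on all of $(0,1)$. \hfill$\Box$

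\subsection{Analysis of Gaussian matrices in a subspace}

The standard Gaussian matrix of a subspace need not be close to its free model, because its variance may be concentrated in a few rows or columns. We therefore choose the covariance by maximizing a determinant, as in the $\ell$-position of \cite{Lew79,FT79}.

\begin{lemma}\label{l:gauss}
For $0<p\le1$ and $0<\delta<1$ there is $\Lambda=\Lambda(p,\delta)$ with the following property. For every subspace $K\subset M_{n,N}$ of dimension $k\ge1$ there are a Gaussian matrix $X$ with values in $K$, and orthogonal projections $P,Q$ of corank at most $2\delta n$, such that
\[ \E\norm{X}_p^p\ge\frac18~,\qquad V(PXQ)\le\Lambda~,\qquad v(PXQ)\le\Lambda\sqrt{\frac{2n}k} . \]
\end{lemma}

{\bf Proof of Lemma \ref{l:gauss}}

The linear maps $T:\R^k\to K$ with $\E\norm{Tg}_p^p\le1$ form a compact neighborhood of zero. Choose one that maximizes $|\det T|$, computed in a fixed basis of $K$. It is invertible. Write $Tg=\sum_ig_iA_i$, and decompose $A_i=A_i'+A_i''$ as in Theorem \ref{t:known}(3).

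First we construct $P$ and $Q$. Put $L=(C_p/\delta)^{2/p}$. The matrix $\sum_iA_i'A_i'^*$ has at most $\delta n$ eigenvalues above $L$. Let $P_1$ be its spectral projection for $[0,L]$. Then
\[ \Tr\sum_iA_i'^*P_1A_i'\le L^{1-p/2}C_pn=\delta Ln . \]
So $\sum_iA_i'^*P_1A_i'$ also has at most $\delta n$ eigenvalues above $L$. Let $Q_1$ be its spectral projection for $[0,L]$. The Gaussian matrix with coefficients $P_1A_i'Q_1$ has $V\le\sqrt L$. Exchanging rows and columns, we find projections $P_2,Q_2$ of corank at most $\delta n$ with the same property for the $A_i''$.

Let $P$ project onto the intersection of the ranges of $P_1$ and $P_2$, and define $Q$ likewise. The parameter $V$ is subadditive in the coefficients and does not increase under compression. Hence
\[ V\big(P(Tg)Q\big)\le\Lambda:=2\sqrt L . \]

Next we make $v$ small. The map $x\mapsto P(Tx)Q$, from $\R^k$ to $M_{n,N}$ with the Hilbert--Schmidt norm, has squared singular values whose sum is at most $\Lambda^2n$. Let $\Pi$ be the orthogonal projection of $\R^k$ that annihilates its $k_0=\lfloor k/2\rfloor$ leading singular vectors, and set $X=T\Pi g$. Then $v(PXQ)^2\le2\Lambda^2n/k$. Also $V(PXQ)\le\Lambda$, because in a basis adapted to $\Pi$ we have only deleted coefficients.

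It remains to bound $E=\E\norm{X}_p^p>0$ from below. We have $2(I-\Pi)g=g+(I-2\Pi)g$, and $I-2\Pi$ is orthogonal. Hence $\E\norm{T(I-\Pi)g}_p^p\le2$. Define $a,b>0$ by $a^p=1/(2E)$ and $b^p=1/4$. The map $T_1=T(a\Pi+b(I-\Pi))$ satisfies $\E\norm{T_1g}_p^p\le1$. The maximality of $|\det T|$ gives $a^{k-k_0}b^{k_0}\le1$. Since $k_0\le k-k_0$ and $b<1$, we get $ab\le1$, that is, $E\ge1/8$. \hfill$\Box$

\subsection{Proofs of Theorems \ref{t:main} and \ref{t:sharp} and of Corollary \ref{c:radii}\label{sub3.3}}
\mbox{}

\medskip

{\bf Proof of Theorem \ref{t:main}}

Let $d_L$ be the L\'evy distance, which metrizes weak convergence. Fix $\delta\in(0,1)$. Apply Lemma \ref{l:gauss} to $K_n$, and put $Y=PXQ$. Then $V(Y)\le\Lambda$ and $v(Y)\to0$.

By Theorem \ref{t:known}(2), the measure $\nu_Y^{free}$ is supported in $[0,2\Lambda]$, and each of its even moments differs from that of $\E\nu_Y$ by $o(1)$. The method of moments, applied along subsequences on which $\nu_Y^{free}$ converges, shows that
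\[ \E\int\phi\,d\nu_Y-\int\phi\,d\nu_Y^{free}\to0 \]
for every bounded Lipschitz function $\phi$.

By (\ref{eq:mirsky}), $\int\phi\,d\nu_Y$ is a Lipschitz function of $g$ with constant $\mathrm{Lip}(\phi)\,v(Y)/\sqrt n$. By Gaussian concentration, a deviation of any fixed size from its mean has probability at most $e^{-n}$ for large $n$. Finitely many test functions, depending only on $\delta$ and $\Lambda$, control the L\'evy distance to a measure on $[0,2\Lambda]$ up to $\delta$. Therefore $d_L(\nu_Y,\nu_Y^{free})\le\delta$ with probability $1-O(e^{-n})$.

The matrix $X-Y$ has rank at most $4\delta n$. So the distribution functions of $\nu_X$ and $\nu_Y$ differ by at most $4\delta$, and
\begin{equation}\label{eq:levy}
d_L(\nu_X,\nu_Y^{free})\le5\delta\qquad\mbox{with probability }1-O(e^{-n}) .
\end{equation}

We also have $n^{-3/2}\norm{X}_{HS}^p\le\norm{X}_p^p\le\norm{X}_{HS}^p$. All moments of the Euclidean norm of a centered Gaussian vector are comparable, so
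\[ \E\norm{X}_p^{2p}\le C(p)\,n^3\big(\E\norm{X}_p^p\big)^2 . \]
By the Paley--Zygmund inequality, $\norm{X}_p^p\ge1/16$ with probability at least $c(p)n^{-3}$. For large $n$, some realization of $X$ satisfies both this bound and the one in (\ref{eq:levy}).

Multiply this realization by $\norm{X}_p^{-1}\le16^{1/p}$, and dilate $\nu_Y^{free}$ by the same factor. The L\'evy distance grows by a factor of at most $16^{1/p}$. The profile of the dilated free law is $(n/N)$-steep by Lemma \ref{l:free}.

Since $\delta$ was arbitrary, we obtain matrices $X_n\in K_n$ with $\norm{X_n}_p=1$, and measures $\tilde\nu_n$ with $(n/N)$-steep profiles, such that $d_L(\nu_{X_n},\tilde\nu_n)\to0$. The measures $\nu_{X_n}$ have $p$-th moment one, so they are tight. Along a subsequence, $\nu_{X_n}$ and $\tilde\nu_n$ have a common weak limit. Both sequences of profiles converge to its profile $f$ at the continuity points of $f$. Since $q_{n/N}\to q_\gamma$ pointwise and $f$ is right continuous, $f$ is $\gamma$-steep. \hfill$\Box$

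\medskip

{\bf Proof of Theorem \ref{t:sharp}}

Both parts follow from the net argument of \cite{FLM77}. Put $\delta=\eps/5$. Let $f$ be a profile with $1\le\norm{f}_s\le2$. Let $Z=Tg$ be a real Gaussian matrix such that
\[ \E\norm{f_Z-f}_s\le\delta\qquad\mbox{and}\qquad\norm{Tx}_s\le\lambda|x|\quad\mbox{for all }x . \]
Take independent copies $Z_1,\ldots,Z_k$ of $Z$, and put $Z(x)=\sum_ix_iZ_i$. For a unit vector $x$ this matrix has the law of $Z$. By (\ref{eq:mirsky}) and Gaussian concentration, $\norm{f_{Z(x)}-f}_s>2\delta$ has probability at most $\exp(-\delta^2/(2\lambda^2))$.

The unit sphere has a $\delta$-net with at most $(3/\delta)^k$ points. So if
\[ k<\frac{\delta^2}{2\lambda^2\log(3/\delta)}~, \]
some realization has $\norm{f_{Z(x)}-f}_s\le2\delta$ on the whole net. For all unit vectors $x$ it then satisfies $\norm{Z(x)}_s\le(2+2\delta)/(1-\delta)\le3$, and hence $\norm{f_{Z(x)}-f}_s\le5\delta=\eps$. Since $\eps<1$, the map $x\mapsto Z(x)$ is injective. Its range is the required subspace.

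For (1), take $f=q_\gamma$, and let $Z$ have independent $\mathcal N(0,1/N)$ entries. The Marchenko--Pastur theorem and the boundedness of the moments of $\norm{Z}$ give $\E\norm{f_Z-q_\gamma}_s\to0$. We can take $\lambda=n^{-1/s}N^{-1/2}$.

For (2), take $s=2$ and $f=1$. Let $R_1,\ldots,R_j$ be anticommuting real symmetric involutions of size $2^j$. For $x\in\R^j$, all singular values of $R(x)=\sum_ix_iR_i$ equal $|x|$. Let $Z$ be block diagonal with $\lfloor n/2^j\rfloor$ independent blocks distributed as $R(g)/\sqrt j$, completed by zeros. Then
\[ \E\norm{f_Z-1}_2^2\le\frac2j+\frac{2^j}n~,\qquad\lambda^2=\frac{2^j}{jn} . \]
It suffices to fix $j>2/\delta^2$. \hfill$\Box$

\medskip

The applications use steepness through two inequalities.

\begin{lemma}\label{l:cheb}
Let $f$ be $\gamma$-steep, with $\norm{f}_p<\infty$. For $0<\beta\le1$ and $0<p<s<\infty$,
\[ \int_\beta^1f^p\le\frac{\norm{f}_p^p}{\norm{q_\gamma}_p^p}\int_\beta^1q_\gamma^p~,\qquad\norm{f}_s\ge\frac{\norm{q_\gamma}_s}{\norm{q_\gamma}_p}\,\norm{f}_p . \]
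\end{lemma}

{\bf Proof}

Write $f=\psi q_\gamma$ with $\psi$ nonincreasing. Let $\langle\cdot\rangle$ be the average over $(0,1)$ with weight proportional to $q_\gamma^p$. Chebyshev's inequality for monotone functions gives $\langle\psi^p1_{(\beta,1)}\rangle\le\langle\psi^p\rangle\langle1_{(\beta,1)}\rangle$, which is the first claim. Together with Jensen's inequality it also gives
\[ \langle\psi^sq_\gamma^{s-p}\rangle\ge\langle\psi^s\rangle\langle q_\gamma^{s-p}\rangle\ge\langle\psi^p\rangle^{s/p}\langle q_\gamma^{s-p}\rangle , \]
which is the second. \hfill$\Box$

\medskip

{\bf Proof of Corollary \ref{c:radii}}

(1) Suppose that $\norm{X}_s\le\lambda\norm{X}_p$ on $K_n$ for infinitely many $n$. Apply Theorem \ref{t:main} to these subspaces with the exponent $p_0=\min(p,1)$. H\"older's inequality gives $\norm{X_n}_p\le\norm{X_n}_s^{\,\theta}$ for some fixed $\theta\in[0,1)$. So $\norm{X_n}_s$ is bounded.

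The functions $f_{X_n}^{p_0}$ and $f_{X_n}^p$ are therefore uniformly integrable. It follows that $\norm{f}_{p_0}=1$ and $\norm{X_n}_p\to\norm{f}_p>0$. Fatou's lemma gives $\norm{f}_s\le\lambda\norm{f}_p$. By Lemma \ref{l:cheb}, $\lambda\ge\norm{q_\gamma}_s/\norm{q_\gamma}_p$.

(2) Apply Theorem \ref{t:sharp}(1) with $s=\max(p,2)$, and let $\eps$ tend to zero slowly. \hfill$\Box$

\section{Performance Bounds for Arbitrary Designs\label{sec4}}

We now derive two bounds from the results of section \ref{sec3}. The first holds for every measurement map, and the second for every large subspace of a bipartite quantum system.

\subsection{The critical rank for exact recovery}

For $0<p\le1$ define $\beta_p(\gamma)$ by
\begin{equation}\label{eq:betap}
\int_0^{\beta_p(\gamma)}q_\gamma^p=\frac12\int_0^1q_\gamma^p .
\end{equation}
Since $q_\gamma$ is strictly decreasing, $0<\beta_p(\gamma)<1/2$.

For $\gamma=1$ the density (\ref{eq:MP}) is $\sqrt{4-t^2}/\pi$. The interval $(2\cos\vartheta,2)$ has mass $(2\vartheta-\sin2\vartheta)/\pi$, and it carries the fraction $\sin^3\vartheta$ of the first moment. Hence $\beta_1(1)$ is the constant $\beta_*$ of (\ref{eq:beta}).

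\begin{thm}\label{t:rec}
Let $\F=\R$ or $\C$ and $0<p\le1$. Suppose that $n/N\to\gamma$ and $r/n\to\beta\in[0,1]$. There are constants $c,C>0$ such that the following hold for all large $n$.
\begin{enumerate}
\item If $\beta<\beta_p(\gamma)$, then $D_p(n,N,r)\ge cn^2$.
\item If $\beta>\beta_p(\gamma)$, then $D_p(n,N,r)\le Cn$.
\item If $\beta<1/2$, then $D_p(n,N,r)\ge cn$.
\end{enumerate}
Moreover, $D_p(n,N,r)=0$ whenever $2r\ge n$.
\end{thm}

{\bf Proof}

Every subspace is the kernel of some linear map. By Theorem \ref{t:nsp}, $D_p(n,N,r)$ is therefore the largest dimension of a subspace whose nonzero elements satisfy
\begin{equation}\label{eq:nsp2}
\int_{r/n}^1f_X^p>\frac12\norm{X}_p^p .
\end{equation}
No matrix satisfies this when $2r\ge n$.

We prove (2) by contradiction. If it fails, there are subspaces $K_n$ satisfying (\ref{eq:nsp2}) with $\dim K_n/n\to\infty$ along a subsequence. Take $X_n$ and $f$ from Theorem \ref{t:main}. Fatou's lemma gives $\norm{f}_p\le1$. Since $f_{X_n}(\alpha)^p\le1/\alpha$, bounded convergence applies away from $\alpha=0$. With Lemma \ref{l:cheb} and (\ref{eq:betap}) we obtain
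\[ \lim_{n\to\infty}\int_{r/n}^1f_{X_n}^p=\int_\beta^1f^p\le\frac1{\norm{q_\gamma}_p^p}\int_\beta^1q_\gamma^p<\frac12 . \]
This contradicts (\ref{eq:nsp2}), because $\norm{X_n}_p=1$.

For (1) put $f=q_\gamma$, and for (3) put $f=1$. In each case $\int_\beta^1f^p>\frac12\int_0^1f^p$. If $\norm{f_X-f}_2\le\eps$, then
\[ \int_0^1|f_X^p-f^p|\le\int_0^1|f_X-f|^p\le\eps^p . \]
So for small $\eps$ and large $n$, condition (\ref{eq:nsp2}) holds on the subspaces given by Theorem \ref{t:sharp} with $s=2$. \hfill$\Box$

\begin{remark}
Part (2) also holds for the weighted objective $\norm{W_1YW_2}_p$ with fixed invertible $W_1,W_2$, since $Y\mapsto W_1YW_2$ preserves rank. It holds for real symmetric and for Hermitian unknowns as well. Indeed, condition (\ref{eq:nsp}) is still necessary there. If $X$ lies in the kernel and $X_r$ keeps its $r$ eigenvalues of largest modulus, then $X_r$ and $X_r-X$ have the same data.
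\end{remark}

\subsection{Entanglement of subspaces}

Identify $M_{n,N}$ with $\C^n\otimes\C^N$. The entanglement entropy of a nonzero vector $X$ is
\[ \mathcal E(X)=-\sum_i\lambda_i\log\lambda_i~,\qquad\lambda_i=\frac{\sigma_i(X)^2}{\norm{X}_{HS}^2} . \]
Its average over the whole space is $\log n-\gamma/2+o(1)$ \cite{Pag93}. Large random subspaces contain only vectors of nearly this entropy \cite{HLW06}. No choice of a large subspace does better than the average.

\begin{corollary}
If $\dim K_n/n\to\infty$, then
\[ \min_{0\ne X\in K_n}\mathcal E(X)\le\log n-\frac\gamma2+o(1) . \]
\end{corollary}

{\bf Proof}

For $p<2$ the entropy is at most the R\'enyi entropy of order $p/2$, that is,
\[ \mathcal E(X)\le\log n+\frac{2p}{2-p}\log\frac{\norm{X}_p}{\norm{X}_2} . \]
By Corollary \ref{c:radii}(1), the minimum of $\mathcal E(X)-\log n$ over $K_n$ is at most $\frac2{2-p}\log\int q_\gamma^p+o(1)$. As $p\uparrow2$, the first term tends to $-\int q_\gamma^2\log q_\gamma^2$. This standard Marchenko--Pastur integral equals $-\gamma/2$. \hfill$\Box$

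\section{Conclusions\label{sec5}}

In a space of $n\times N$ matrices of dimension much larger than $n$, the singular values cannot be uniformly flatter than the Marchenko--Pastur law. This determines the relative rank at which nuclear norm minimization stops saving a fixed fraction of the measurements, whatever the design. It also determines the order of the saving on both sides of that rank, and the optimal scaling constants of large Euclidean sections of the Schatten classes with $p<\infty$.

Several questions are not answered here. We do not treat $\beta=\beta_p(\gamma)$, and we do not find the leading constants in Theorem \ref{t:rec}. In particular, we do not know whether some design attains the benchmark $4r(n-r)$ asymptotically when $r=o(n)$. Nor do we know whether a large fixed multiple of $n$ can replace the hypothesis $\dim K_n/n\to\infty$. Finally, the Euclidean sections of the operator norm have dimension $O(n)$, so the question about their scaling constants (\cite{AS17}, Problem 11.27) lies outside the range of our theorem.

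\end{document}
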